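\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sf}{\mathbb{S}}
\newcommand{\Hy}{\mathbb{H}}
\newcommand{\supp}{\operatorname{supp}}
\def\a{\alpha}
\def\e{\varepsilon}
\def\proof{\noindent{\it Proof: }}
\def\qed{\hfill$\square$\medskip}

\begin{document}

\title{Isometric embeddings of manifolds with constant sectional curvature in subquadratic codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every Riemannian manifold with constant sectional curvature and dimension $n$, in particular every compact hyperbolic or flat one, has a smooth isometric embedding into $\R^N$ with $N\leq Cn^{5/3}$, where $C$ is an absolute constant.
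\end{abstract}

\section{Introduction}

By Nash's theorem \cite{nash2}, every Riemannian manifold $M^n$ is a submanifold of some Euclidean space $\R^N$. For compact $M^n$ one can take $N=(n+2)(n+3)/2$ \cite{pdr} (see also \cite{gunther}). The order $n^2$ cannot be lowered in general, since a generic metric has no smooth isometric immersion, even locally, if $N<n(n+1)/2$ \cite{gr}. Metrics of constant curvature are far from generic, and how many dimensions they need is an old question. See \cite{moore2} and \cite{descendants} for surveys of open problems in this area.

Locally the answer is linear in $n$: for hyperbolic space $\Hy^n$ it is $2n-1$ \cite{cartan}. The whole of $\Hy^n$ was isometrically immersed into $\R^{6n-5}$ in \cite{blanusa} and into $\R^{4n-3}$ in \cite{henke}, but these constructions rely on global coordinates and do not pass to compact quotients. For compact manifolds, $N\geq 2n$ is necessary if the curvature is zero or negative \cite{ck}, \cite{otsuki}, and also for spherical space forms other than the sphere \cite{moore}. For $n=2$ this bound is attained by immersions, according to the recent preprint \cite{openai}. In high dimensions, however, we know of no upper bound of order less than $n^2$ for compact hyperbolic manifolds, or for compact flat manifolds with arbitrary holonomy. Even for flat tori, the constructions in \cite{controlled} use at least $n(n+1)/2+n+1$ dimensions.

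The purpose of this article is to show that the quadratic order is never needed in constant curvature. We prove that $Cn^{5/3}$ dimensions suffice for a smooth isometric embedding of any such manifold, compact or not, whatever its fundamental group. We do not claim that the exponent $5/3$ is optimal.

Two devices in our proof resemble those used by Manfio and Tojeiro \cite{mt} to classify constant curvature hypersurfaces of $\Sf^n\times\R$ and $\Hy^n\times\R$. The first is to pass to a flat Euclidean or Lorentzian ambient space, where constant curvature becomes a matter of linear algebra of bilinear forms. There, Moore's theory \cite{moore} is used to diagonalize the forms of a given immersion. Here we diagonalize forms in order to build one. The second is the structure of a rotation hypersurface: a spherical immersion is multiplied by a warping function, and an extra coordinate supplies the missing part of the metric. We use warping functions as cut-offs. Gluing $n+1$ overlapping charts in this way would cost $n^2$ dimensions again. The main point is to diagonalize so that overlapping charts share almost all of their squares, and to choose cut-offs whose own contribution to the metric can be cancelled exactly.

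Several ingredients are borrowed: Nash's twist \cite{nash1}, the alternating cut-offs of \cite{blanusa}, the shifted grids of Kolmogorov and Ostrand \cite{kolmogorov}, \cite{ostrand}, the northwest corner rule of transportation theory, shorted quadratic forms \cite{anderson}, and product trees for polynomials \cite{gg}.

\section{Preliminaries}

All manifolds, maps and tensors are of class $C^\infty$, and $C$ stands for an absolute constant, not always the same. Throughout, $(M^n,g)$, $n\geq 2$, has constant sectional curvature $\kappa$. After a homothety we may assume that $\kappa\in\{-1,0,1\}$.

A small ball centered at $o\in M$ is isometric to a ball centered at $(1,0,\ldots,0)$ in the hyperboloid, the hyperplane $x_0=1$ or the unit sphere of $\R^{n+1}$, according as $\kappa=-1$, $0$ or $1$, with
$$g=\kappa\,dx_0^2+dx_1^2+\cdots+dx_n^2.$$
Two such identifications differ by a linear map. Hence the copies of $\R^{n+1}$ fit together into a flat vector bundle $E$ over $M$, and the position vector $x$ is a section of $E$. A local parallel section of $E^*$, evaluated on $x$, is called a \emph{linear function}. Its value and differential at $o$ can be prescribed arbitrarily.

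By a \emph{form} on an open set we mean a parallel field $p$ of quadratic forms on $E$. It determines a function $p(x)$ and a symmetric $2$-tensor $p[dx]=p(dx,dx)$. We only use forms on open sets whose components lie in small balls. Thus a nonnegative form of rank $r$ is, on each component, a sum of squares of $r$ linear functions.

Given $\eta\in(0,1)$, let $q_o=\eta x_0^2+x_1^2+\cdots+x_n^2$, a positive definite form near $o$. For $\kappa\neq0$, the function $Q=q_o(x)$ satisfies $1-\kappa Q=(1-\kappa\eta)x_0^2$. It follows that, for every $\kappa$,
\begin{equation}\label{eq:g}
g=q_o[dx]+\frac{\kappa}{4(1-\kappa Q)}\,dQ^2 .
\end{equation}

\begin{lemma}\label{le:centers}
If $m$ small balls with centers $o_1,\ldots,o_m$ contain a point $x$, then there is a subspace of $E_x$ of codimension at most $m$ on whose vectors $v$ the covector $q_{o_i}(v,\cdot)$ does not depend on $i$.
\end{lemma}
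\proof If $\kappa\neq 0$, the form $q_o-(\eta-\kappa)x_0^2$ does not depend on $o$, so we take the common kernel of the $m$ functions $x_0$. If $\kappa=0$, we take the vectors with $x_0(v)=0$ that are orthogonal to all $o_i-o_1$.\qed

\begin{definition}{\em A symmetric $2$-tensor $h$ on a manifold $X$ has \emph{cost at most $N$} if $h=|dF|^2:=\sum_i dF_i^2$ for some map $F\colon X\to\R^N$.}
\end{definition}

Cost is subadditive, and it does not increase under pull-back or multiplication by a nonnegative constant. A constant nonnegative tensor on $\R^p$ has cost at most $p$, and $f(y)dy^2$, with $f>0$ on an interval, has cost one. We also need Nash's theorem with a quadratic bound.

\begin{theorem}\label{thm:nash}{\em \cite{nash2}, \cite[3.1.7]{pdr}} The metric of a compact Riemannian manifold of dimension $p$ has cost at most $\nu(p)=(p+2)(p+3)/2$.
\end{theorem}

By extension to a torus, a tensor that is positive definite along a compact subset of $\R^p$ or of $\R^{p-1}\times\Sf^1$ has cost at most $\nu(p)$ near that subset.

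\section{A basic lemma}

In this section we construct the partitions of unity to be used later. Call a function $f\geq0$ \emph{tame} if, for every $\theta\in(0,1)$, each partial derivative of $f$ is locally bounded by a constant times $f^\theta$. Positive functions are tame, and so is the standard bump function $\exp(-1/(r^2-|t-t_0|^2))$, extended by zero. Finite sums, products and pull-backs of tame functions are tame.

\begin{lemma}\label{le:tame}
Let $f$ be tame, let $U$ be an open set containing $\supp f$, and let $\Psi(s,x)$ be a map on $\R\times U$ that is periodic in $s$. Then $\sqrt f\,\Psi(\log f,\cdot)$, extended by zero, is smooth, and its derivatives vanish where $f=0$. In particular, $\sqrt f$ is smooth.
\end{lemma}
\proof On $\{f>0\}$, each derivative of $\log f$ of positive order is locally $O(f^{-\vartheta})$ for every $\vartheta>0$. Hence all derivatives of our map are locally $O(f^{1/4})$, and they tend to zero at the boundary of $\{f>0\}$.\qed

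Recall that, for any $\tau>0$, the open cubes of the $m+1$ grids with vertex sets
\begin{equation}\label{eq:grids}
\tau\Big(\Z^m+\frac{e}{m+1}(1,\ldots,1)\Big),\qquad 1\leq e\leq m+1,
\end{equation}
cover $\R^m$. Indeed, each coordinate of a point puts it on the walls of at most one grid.

\begin{lemma}\label{le:basic}
Let $\Omega_1,\ldots,\Omega_D$ be open sets covering a compact set $K\subset\R^m$, and let $L\geq1$. Then there are finitely many tame functions $f_\a$ with compact support, and maps $s_\a\colon\{1,\ldots,L\}\to\{1,\ldots,D\}$, such that:
\begin{itemize}
\item[$(i)$] $\sum_\a f_\a>0$ on $K$.
\item[$(ii)$] The $f_\a$ can be given $m+1$ colors so that functions of the same color have disjoint supports.
\item[$(iii)$] $\supp f_\a\subset\Omega_{s_\a(a)}$ for all $a$.
\item[$(iv)$] For each $t\in\R^m$, the function $(a,i)\mapsto a+i$ is injective on
$$\Pi(t)=\{(a,s_\a(a)):1\leq a\leq L,\ t\in\supp f_\a\},$$
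and at most $2D$ pairs in $\Pi(t)$ share their first entry with another pair.
\end{itemize}
\end{lemma}
\proof Let $\rho_1,\ldots,\rho_D$ be a continuous partition of unity on $K$ with $\supp\rho_i\subset\Omega_i$, and set $S_i=\rho_1+\cdots+\rho_i$. Take the cubes in (\ref{eq:grids}) so small that a cube meeting $\supp\rho_i$ lies in $\Omega_i$, and that each $S_i$ varies by less than $1/L$ on the part of $K$ in any two intersecting cubes. Let $\a$ run over the cubes that meet $K$, colored by their grids. By compactness, we can choose sums $f_\a$ of bump functions, supported in these cubes, so that $(i)$ holds. Then $(ii)$ is clear.

Choose $t_\a\in K$ in the cube $\a$, and let $s_\a(a)$ be the least $i$ with $S_i(t_\a)\geq a/L$. Then $\rho_i(t_\a)>0$ for this $i$, which gives $(iii)$.

If the cubes $\a$ and $\beta$ meet, $a<a'$ and $i'=s_\beta(a')$, then
$$S_{i'}(t_\a)>S_{i'}(t_\beta)-1/L\geq a/L,$$
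so $s_\a(a)\leq s_\beta(a')$. Hence $a+i$ is injective on $\Pi(t)$, and $\Pi(t)$ has fewer than $L+D$ elements. If it is nonempty, then every $a$ occurs as a first entry, and $(iv)$ follows.\qed

\section{Rotation maps}

If $F$ takes values in the sphere of radius $\e$ about the origin and $\varphi$ is a function, then
\begin{equation}\label{eq:rot}
|d(\varphi F)|^2=\varphi^2|dF|^2+\e^2d\varphi^2.
\end{equation}
This is the computation behind the metric of a rotation hypersurface. A tensor of cost at most $N$ is induced by a map into a sphere of any given radius $\e$ in $\R^{2N}$: it suffices to wrap each coordinate, at unit speed, around a circle of radius $\e/\sqrt N$. We draw two consequences.

\begin{lemma}\label{le:glue}
Let $z\colon X\to\R^p$ take values in a compact set $Z$, and let $w_\mu=f_\mu\circ z$, where the $f_\mu$ are finitely many tame functions defined near $Z$. Assume that the indices $\mu$ are divided into $S$ classes so that, at each point, at most one $w_\mu$ in each class is nonzero. Let $h_\mu$ be a tensor of cost at most $N$ on an open set containing $\supp w_\mu$. Then, for every $\lambda>0$, the tensor
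$$\sum_\mu w_\mu h_\mu+\lambda|dz|^2$$
has cost at most $2SN+\nu(p)$.
\end{lemma}
\proof Write $h_\mu=|dF_\mu|^2$, with $F_\mu$ taking values in the sphere of radius $\e$ in $\R^{2N}$. For each class, add up the maps $\sqrt{w_\mu}\,F_\mu$. Each of them vanishes, with its differential, where $w_\mu=0$. By (\ref{eq:rot}), the resulting map into $\R^{2SN}$ induces $\sum w_\mu h_\mu+\e^2z^*\Theta$, where $\Theta=\sum(d\sqrt{f_\mu})^2$. For small $\e$, the Euclidean metric multiplied by $\lambda$, minus $\e^2\Theta$, is positive definite along $Z$. Apply Theorem \ref{thm:nash} to it.\qed

\begin{lemma}\label{le:average}
Let $w_\mu$ be a finite tame partition of unity on $X$, and let $\ell_\mu$ be functions on open sets containing $\supp w_\mu$. Assume that $u=\sum w_\mu\ell_\mu$ is bounded and that $|\ell_\mu-u|\leq\xi$ for a constant $\xi>0$. Then there are maps $G_\mu\colon X\to\R^{30}$, vanishing with their differentials where $w_\mu=0$, such that
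$$\sum_\mu|dG_\mu|^2=\sum_\mu w_\mu\,d\ell_\mu^2-\frac12du^2+17\xi^2\sum_\mu(d\sqrt{w_\mu})^2.$$
\end{lemma}
\proof On $\R^2\times\Sf^1$, with coordinates $(v,u,s)$, the tensor
$$dv^2+\tfrac12du^2-4v\,du\,ds+16\xi^2ds^2$$
is positive definite where $|v|\leq\xi$. On any compact part of this region it is therefore induced by a map $\Psi$ into the sphere of radius $\xi$ in $\R^{2\nu(3)}=\R^{30}$. Set $\varphi_\mu=\sqrt{w_\mu}$, $v_\mu=\ell_\mu-u$ and
$$G_\mu=\varphi_\mu\Psi(v_\mu,u,\log\varphi_\mu).$$
This map is smooth by Lemma \ref{le:tame}, and (\ref{eq:rot}) gives
$$|dG_\mu|^2=w_\mu dv_\mu^2+\tfrac12w_\mu du^2-2v_\mu\,du\,dw_\mu+17\xi^2d\varphi_\mu^2.$$
Differentiating $\sum w_\mu v_\mu=0$ yields $\sum w_\mu dv_\mu=-\sum v_\mu dw_\mu$. Hence
$$\sum w_\mu d\ell_\mu^2=\sum w_\mu dv_\mu^2-2\,du\sum v_\mu dw_\mu+du^2,$$
and the statement follows by comparing the two formulas.\qed

\section{An auxiliary embedding}

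Set
$$L=2n+1,\qquad m=\lceil n^{1/3}\rceil,\qquad k=\lceil (L+1)/m\rceil.$$
From now on, $1\leq a\leq L$, $1\leq i\leq m$ and $1\leq j\leq k$. We first define some functions on $\R^L$ that do not depend on $M$.

Choose $km\geq L+1$ distinct numbers $\theta_{ji}\in(-1,1)$ and let
$$T_{ji}(y)=T_0\prod_a(\theta_{ji}-\cos y_a)^2,\qquad y\in\R^L.$$
These periodic functions have no common zero, so we can choose the constant $T_0$ so that $\max_{j,i}T_{ji}\geq2$ everywhere. The components of $\{T_{ji}>0\}$ are boxes with sides shorter than $2\pi$.

Let $t_j=(T_{j1},\ldots,T_{jm})$, and let $T_1$ be an upper bound for all $T_{ji}$. Apply Lemma \ref{le:basic} to
$$K=\{t\in[0,T_1]^m:\max_i t_i\geq2\},\qquad\Omega_i=\{t\in\R^m:t_i>1\},$$
and fix the resulting $f_\a$ and $s_\a$. The function $A=\sum_{j,\a}f_\a(t_j)$ is positive. Define
$$z_j=(t_j,A),\qquad w_{j\a}=\frac{f_\a(t_j)}{A},\qquad w_{jia}=\sum_{\a:\,s_\a(a)=i}w_{j\a}.$$
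The maps $z_j$ take values in a compact subset $Z$ of $\R^m\times(0,\infty)$, and $w_{j\a}$, $w_{jia}$ are tame functions of $z_j$. Moreover,
$$\sum_{j,\a}w_{j\a}=1,\qquad\sum_{j,i}w_{jia}=1,\qquad\supp w_{jia}\subset\{T_{ji}>1\}.$$

\begin{lemma}\label{le:circuit}
There is $\gamma>0$ such that the tensor $|dy|^2-\gamma\sum_j|dz_j|^2$ on $\R^L$ has cost at most $C(n\log n+km^2)$.
\end{lemma}
\proof Call $G\colon\R^p\to\R^q$ \emph{$N$-cheap} if, near each compact set, $|dy|^2-\gamma|dG|^2$ has cost at most $N$ for all small $\gamma>0$. Affine maps are $p$-cheap, and all maps are $\nu(p)$-cheap by Theorem \ref{thm:nash}. The numbers $N$ add up under Cartesian products. They also add up under composition, because
$$|dy|^2-\gamma\gamma'|d(G'\circ G)|^2=(|dy|^2-\gamma|dG|^2)+\gamma\,G^*(|dy'|^2-\gamma'|dG'|^2).$$

The tensor $|dy|^2-\frac12\sum_a(d\cos y_a)^2$ has cost at most $L$ on all of $\R^L$. So it suffices to show that $(z_1,\ldots,z_k)$ is a $C(n\log n+km^2)$-cheap function of $(\cos y_1,\ldots,\cos y_L)$.

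Multiplication of two polynomials of degree at most $r$, as a map on their coefficients, is $Cr$-cheap. Indeed, it consists of evaluating at $2r+1$ points, which is linear, taking $2r+1$ products of two numbers, and interpolating, which is linear. Multiply the $L$ polynomials $\theta-\cos y_a$ in pairs, then the results in pairs, and so on. Each of the $\lceil\log_2L\rceil$ rounds is $CL$-cheap. Evaluating the product at the $\theta_{ji}$ and squaring is $CL$-cheap, and gives the $t_j$. Finally, $t_j\mapsto(t_j,\sum_\a f_\a(t_j))$ is $\nu(m)$-cheap, and the $z_j$ are linear in these outputs.\qed

Now fix an embedding $\Phi\colon M\to\R^L$ and a relatively compact open set $M_0\subset M$. Let $\delta>0$ be small. The constants implied by $O(\cdot)$ may depend on everything fixed so far, but not on $\delta$. The open set
$$U_{ji}=\{x\in M_0:T_{ji}(\Phi(x)/\delta)>0\}$$
is a disjoint union of finitely many open \emph{cells}, one for each box that meets $\Phi(M_0)/\delta$. Since $\Phi$ is an embedding, the cells have diameter $O(\delta)$. Choose a center $o$ in each cell.

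Let $\ell_{jia}$ be the function on $U_{ji}$ that coincides, on each cell, with the linear function having the same value and differential as $\Phi_a$ at the center. Then
\begin{equation}\label{eq:taylor}
\ell_{jia}-\Phi_a=O(\delta^2),\qquad d\ell_{jia}-d\Phi_a=O(\delta).
\end{equation}
Let $q_{ji}$ be the form on $U_{ji}$ that equals $q_o$ on each cell, with $\eta=1/(20m(n+1))$. For small $\delta$ we have
\begin{equation}\label{eq:small}
q_{ji}(x)\leq2\eta .
\end{equation}

The next lemma replaces $\Phi$ by a map that is glued from the $\ell_{jia}$ with weights depending only on the map itself.

\begin{lemma}\label{le:u}
For small $\delta$ there is $u\colon M_0\to\R^L$ such that $u-\Phi=O(\delta^2)$, $du-d\Phi=O(\delta)$, the set $\{T_{ji}(u/\delta)>1\}$ is contained in $U_{ji}$, and
\begin{equation}\label{eq:u}
u_a=\sum_{j,i}w_{jia}(u/\delta)\,\ell_{jia}.
\end{equation}
\end{lemma}
\proof Choose $\rho>0$ so that each $T_{ji}$ varies by less than $1/2$ between points at distance at most $\rho$. If $|u-\Phi(x)|\leq\rho\delta$ and $T_{ji}(u/\delta)>1$, then $T_{ji}(\Phi(x)/\delta)>1/2$, so $x\in U_{ji}$. Hence
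$$B_a(x,u)=\sum_{j,i}w_{jia}(u/\delta)\big(\ell_{jia}(x)-\Phi_a(x)\big)$$
is well defined and smooth for $|u-\Phi(x)|\leq\rho\delta$. By (\ref{eq:taylor}), $B=O(\delta^2)$, and its first derivatives in $x$ and in $u$ are $O(\delta)$.

Equation (\ref{eq:u}) reads $u=\Phi(x)+B(x,u)$. For small $\delta$, the right-hand side is a contraction of the ball $|u-\Phi(x)|\leq\rho\delta$ into its interior. The fixed point is smooth in $x$ by the implicit function theorem, and it satisfies $du-d\Phi=O(\delta)+O(\delta)\,du$. The estimates follow.\qed

From now on, $t_j$, $z_j$, $w_{j\a}$ and $w_{jia}$ are regarded as maps on $M_0$, by composition with $u/\delta$.

\section{Decomposition of the metric}

The goal of this section is the following estimate.

\begin{proposition}\label{prop:dec}
Let $\delta$ be small. Then, for all sufficiently small $c>0$ and all $\lambda>0$, the tensor
$$g-c\sum_{j,i,a}w_{jia}\,d\ell_{jia}^2+\lambda\sum_j|dz_j|^2$$
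has cost at most $Ck(n+m^3)$ on $M_0$.
\end{proposition}

To deal with the last term of (\ref{eq:g}), which is negative in the hyperbolic case, set
$$H_\Lambda(p)=p[dx]-\Lambda\,\big(d(p(x))\big)^2$$
for a form $p$ and a constant $\Lambda\geq0$.

\begin{lemma}\label{le:H}
\begin{itemize}
\item[$(i)$] If $p=p_1+\cdots+p_r$, then $H_\Lambda(p)-\sum_b H_{r\Lambda}(p_b)$ has cost at most $r$.
\item[$(ii)$] If $p\geq0$ has rank at most $r$ and $4\Lambda(n+1)p(x)<1$, then $H_\Lambda(p)$ has cost at most $2r$.
\end{itemize}
\end{lemma}
\proof With $Y_b=p_b(x)$, the difference in $(i)$ is $\Lambda\big(r\sum dY_b^2-(\sum dY_b)^2\big)$, a constant nonnegative tensor in the variables $Y_b$. For $(ii)$ we may assume that $1\leq r\leq n+1$. Write $p=\sum_{b=1}^r\ell_b^2$ and use $(i)$, noting that $H_{r\Lambda}(\ell_b^2)=(1-4r\Lambda\ell_b^2)\,d\ell_b^2$ has cost at most one.\qed

For a nonnegative quadratic form $P$ on a vector space and a subspace $W$, let
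$$P^W(v)=\min_{w\in W}P(v-w).$$
Both $P^W$ and $P-P^W$ are nonnegative quadratic forms, and the rank of $P^W$ is at most the codimension of $W$. The formula
\begin{equation}\label{eq:short}
(P-P^W)(v)=\max_{w\in W}\big(2P(v,w)-P(w,w)\big)
\end{equation}
shows that $P-P^W$ depends only on the covectors $P(w,\cdot)$, $w\in W$. If $P$ is positive definite and $W\subset W'$, then $P^W-P^{W'}$ is nonnegative of rank $\dim W'-\dim W$.

Fix $j$ and drop it from the notation. Thus $t\colon M_0\to\R^m$ stands for $t_j$, and so on. By Lemmas \ref{le:basic} and \ref{le:u}, the open set
$$U_\a=t^{-1}\Big(\bigcap_a\Omega_{s_\a(a)}\Big)$$
contains $\supp w_\a$ and lies in $U_{s_\a(a)}$ for every $a$. On $U_\a$ define
$$\ell^\a_a=\ell_{s_\a(a)\,a},\qquad q_\a=q_{s_\a(1)},\qquad R_\a=\sum_a(\ell^\a_a)^2.$$
There are finitely many cells, and the data of each extend to a closed ball containing it. So we can take $c>0$ so small that all the forms $\frac12q_\a-cR_\a$ are positive definite.

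\begin{lemma}\label{le:group}
Let either $P_\a=q_\a$ for all $\a$ and $\Lambda=1$, or $P_\a=\frac12q_\a-cR_\a$ for all $\a$ and $\Lambda=0$. Then $\sum_\a w_\a H_\Lambda(P_\a)+\lambda|dz|^2$ has cost at most $C(n+m^3)$ for every $\lambda>0$.
\end{lemma}
\proof We proceed in three steps. All subspaces and forms below are obtained from parallel data by canonical operations, so they are parallel.\vspace{1ex}

\noindent{\em Step 1: we split each $P_\a$ into $m$ blocks.} Let $l=\lceil L/m\rceil$ and
$$W^\a_b=\bigcap_{a\leq bl}\ker\ell^\a_a\quad(0\leq b<m),\qquad W^\a_m=0,$$
so that $W^\a_0=E$. By (\ref{eq:taylor}), for small $\delta$ the $d\ell^\a_a$ span $T^*M$. Hence the common kernel of all $\ell^\a_a$ in $E$ has dimension at most one, and $\dim W^\a_{b-1}-\dim W^\a_b\leq l+1$ for $1\leq b\leq m$. The forms
$$P_{\a b}=P_\a^{W^\a_b}-P_\a^{W^\a_{b-1}},\qquad1\leq b\leq m,$$
are nonnegative, have rank at most $l+1$, and add up to $P_\a$.\vspace{1ex}

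\noindent{\em Step 2: overlapping blocks have a large common part.} Let $K'=\bigcup_\a\supp f_\a$. For $\tau\in K'$, put $\sigma(\tau)=\{\a:\tau\in\supp f_\a\}$. Choose a neighborhood of $\tau$ that misses $\supp f_\a$ for $\a\notin\sigma(\tau)$ and lies in $\bigcap_a\Omega_{s_\a(a)}$ for $\a\in\sigma(\tau)$. By (\ref{eq:grids}), $K'$ is covered by $m+1$ finite families $\mathcal V_1,\ldots,\mathcal V_{m+1}$ of disjoint open cubes, each cube $V$ lying in one of these neighborhoods. Write $\sigma(V)$ for the corresponding $\sigma(\tau)$.

We claim that on $t^{-1}(V)$ there are nonnegative forms $p_b$ such that
\begin{equation}\label{eq:claim}
P_{\a b}-p_b\ \mbox{ is nonnegative of rank at most $10m$, for all }\a\in\sigma(V).
\end{equation}

Call $a$ \emph{stable} if $s_\a(a)$ is the same for all $\a\in\sigma(V)$. By Lemma \ref{le:basic}-$(iv)$, the list of functions $\ell^\a_a$ with $\a\in\sigma(V)$ and $a$ not stable has at most $2m$ members. Let $N'\subset E$ be their common kernel. The forms $q_\a$ involve at most $m$ centers at each point. By Lemma \ref{le:centers}, there is a parallel subspace $N_0\subset N'$, of codimension at most $3m$ in $E$, such that $P_\a(v,\cdot)$ does not depend on $\a\in\sigma(V)$ for $v\in N_0$.

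For $b<m$, let $W_b^+$ be the common kernel of the $\ell^\a_a$ with $a\leq bl$ stable, and let $W_b^-=W_b^+\cap N'$. Set $W_m^\pm=0$. Then
$$W_b^-\subset W_b^\a\subset W_b^+,\qquad\dim W_b^+-\dim W_b^-\leq2m.$$
The subspace
$$N_b=\{v\in N_0:P_\a(v,W_b^+)=0\}\oplus W_b^-$$
does not depend on $\a$ and has codimension at most $5m$. If $v=v_1+v_2$ according to this decomposition, then $v_1$ is $P_\a$-orthogonal to $W^\a_b$ and $v_2\in W^\a_b$. Thus
$$P_\a^{W^\a_b}(v,\cdot)=P_\a(v_1,\cdot),$$
which is independent of $\a$. Consequently $P_{\a b}(v,\cdot)$ is independent of $\a$ for $v$ in $N=N_b\cap N_{b-1}$, a subspace of codimension at most $10m$. By (\ref{eq:short}), $p_b=P_{\a b}-P_{\a b}^{N}$ is independent of $\a$, and (\ref{eq:claim}) follows.

Let $\Omega'_e$ be the union of the cubes in $\mathcal V_e$. As these are disjoint, the $p_b$ define forms $p_{be}$ on $t^{-1}(\Omega'_e)$, of rank at most $l+1$.\vspace{1ex}

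\noindent{\em Step 3: we let different blocks change families at different places.} Apply Lemma \ref{le:basic} to $K'$ and the cover $\Omega'_1,\ldots,\Omega'_{m+1}$, with $m$ in place of $L$, to obtain $f'_\beta$ and $s'_\beta$. Near $K'$ set
$$v_{be}=\sum_{\beta:\,s'_\beta(b)=e}f'_\beta\Big/\sum_\beta f'_\beta ,$$
and compose with $t$. These functions are tame, $\sum_ev_{be}=1$, and $v_{be}$ is supported over $\Omega'_e$. At each point, at most one $v_{be}$ with a given value of $b+e$ is nonzero.

By (\ref{eq:small}) and the choice of $\eta$, Lemma \ref{le:H}-$(ii)$ applies, with $2m\Lambda$ in place of $\Lambda$, to every nonnegative form not exceeding $P_\a$. Using both parts of that lemma and (\ref{eq:claim}), we can write
$$H_\Lambda(P_\a)=\sum_bH_{m\Lambda}(P_{\a b})+X_\a,\qquad H_{m\Lambda}(P_{\a b})=H_{2m\Lambda}(p_{be})+Y_{\a be}.$$
Here $X_\a$ has cost at most $m$ on $U_\a$. The tensor $Y_{\a be}$ has cost at most $20m+2$ on the union of the sets $t^{-1}(V)$ with $V\in\mathcal V_e$ and $\a\in\sigma(V)$, which contains $\supp(w_\a v_{be})$. With $w=\sum_\a w_\a$, we obtain
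$$\sum_\a w_\a H_\Lambda(P_\a)=\sum_{b,e}wv_{be}\,H_{2m\Lambda}(p_{be})+\sum_{\a,b,e}w_\a v_{be}\,Y_{\a be}+\sum_\a w_\a X_\a.$$

All the weights are tame functions of $z$, so Lemma \ref{le:glue} applies to each of the three sums, with $\lambda/3$ in place of $\lambda$. In the first we use the $2m$ classes given by $b+e$, and each term has cost at most $2(l+1)$. In the second we use the $2m(m+1)$ classes given by $b+e$ and the color of $\a$. In the third we use the $m+1$ colors. The total cost is at most $C(ml+m^3)\leq C(n+m^3)$.\qed

\noindent{\em Proof of Proposition \ref{prop:dec}:} Keep $j$ fixed and let $Q_\a=q_\a(x)$. By (\ref{eq:g}), on $U_\a$ we have
$$g-cR_\a[dx]=\tfrac12H_1(q_\a)+H_0(\tfrac12q_\a-cR_\a)+\Big(\frac12+\frac{\kappa}{4(1-\kappa Q_\a)}\Big)dQ_\a^2.$$
The last coefficient is positive by (\ref{eq:small}), so the last term has cost at most one. Multiply by $w_\a$ and sum over $\a$. Apply Lemma \ref{le:group} to the first two terms, and Lemma \ref{le:glue}, with colors as classes, to the third. It follows that
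$$\sum_\a w_{j\a}\,g-c\sum_{i,a}w_{jia}\,d\ell_{jia}^2+\lambda|dz_j|^2$$
has cost at most $C(n+m^3)$ for every $\lambda>0$. It remains to sum over $j$.\qed

\section{The main result}

We can now state and prove our theorem.

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ with the following property. Every Riemannian manifold $M^n$, $n\geq2$, with constant sectional curvature admits a $C^\infty$ isometric embedding into $\R^N$ with $N\leq Cn^{5/3}$.
\end{theorem}

It will follow from the next statement.

\begin{proposition}\label{prop:main}
Let $\Phi\colon M\to\R^{2n+1}$ be an embedding and let $M_0\subset M$ be open and relatively compact. Then there are maps $u\colon M_0\to\R^{2n+1}$, arbitrarily $C^1$-close to $\Phi$, such that $g-c|du|^2$ has cost at most $Cn^{5/3}$ on $M_0$ for some $c>0$.
\end{proposition}
\proof Let $u$ be given by Lemma \ref{le:u}, and write
$$J=\sum_{j,i,a}w_{jia}\,d\ell_{jia}^2,\qquad I=\sum_j|dz_j|^2,\qquad\Theta=\sum_{j,i,a}(d\sqrt{w_{jia}})^2.$$
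By (\ref{eq:taylor}) and Lemma \ref{le:u}, there is $\xi=O(\delta^2)$ with $|\ell_{jia}-u_a|\leq\xi$. Let $\gamma$ be as in Lemma \ref{le:circuit}, and consider the tensors
\begin{align*}
h_1&=g-cJ+\tfrac18c\gamma\delta^2I,& h_2&=J-\tfrac12|du|^2+17\xi^2\Theta,\\
h_3&=|du|^2-\gamma\delta^2I,& h_4&=\tfrac18\gamma\delta^2I-17\xi^2\Theta.
\end{align*}

The $j$-th part of $\Theta$ is the pull-back by $z_j$ of a tensor defined near $Z$ that does not depend on $\delta$. Since $\xi^2=O(\delta^4)$, for small $\delta$ the $j$-th part of $h_4$ is the pull-back of a tensor that is positive definite along $Z$. So $h_4$ has cost at most $k\nu(m+1)$. Fix such a $\delta$.

By Lemma \ref{le:circuit}, applied with $y=u/\delta$, the cost of $h_3$ is at most $C(n\log n+km^2)$.

For each $a$, apply Lemma \ref{le:average} to (\ref{eq:u}). This gives maps $G_{jia}$ with $\sum|dG_{jia}|^2=h_2$. By Lemma \ref{le:basic}-$(iv)$, for given $j$ and $a+i$, at most one $w_{jia}$ is nonzero at each point. Hence the corresponding maps can be added without changing $\sum|dG_{jia}|^2$, and $h_2$ has cost at most $30k(L+m)$.

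Finally, for small $c$ the cost of $h_1$ is at most $Ck(n+m^3)$ by Proposition \ref{prop:dec}. Now
$$h_1+c\,h_2+\frac c4\,h_3+c\,h_4=g-\frac c4|du|^2.$$
Since $k\leq Cn^{2/3}$ and $m^3\leq8n$, the statement follows, with $c/4$ in place of $c$.\qed

\noindent{\em Proof of Theorem \ref{thm:main}:} Suppose first that $M$ is compact. Take $M_0=M$ and let $\Phi$ be given by Whitney's theorem. Choose $u$ in Proposition \ref{prop:main} so close to $\Phi$ that it is an embedding. If $g-c|du|^2=|dF|^2$, then $(F,\sqrt c\,u)$ is an isometric embedding.

In general, let $r\geq0$ be a proper function on $M$, and let $\Phi=(r,\Phi')$, where $\Phi'$ is an embedding into $\R^{2n}$. For each integer $s$, apply Proposition \ref{prop:main} on $M_s=\{|r-s|<2\}$ to obtain $u_s$ and $c_s$. We may assume that $u_s$ is injective on the compact set $D_s=\{|r-s|\leq1\}$, and that its first component $r_s$ satisfies $|r_s-r|<1/20$.

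Let $\beta$ be an odd nondecreasing function that vanishes on $[0,1/10]$ and equals $\pi/4$ on $[1/4,\infty)$. The formulas
$$\theta=s\pi/2+\beta(r_s-s)\quad\mbox{on }\{|r-s|<2/3\}$$
agree on overlaps, so they define a function on $M$. Set $\varphi_s=\cos(\theta-s\pi/2)$ on $D_s$ and $\varphi_s=0$ elsewhere. Then $\varphi_s\geq0$ is smooth, it is supported in $\{|r-s|<1\}$, and $\sum\varphi_s^2=1$. For any positive numbers $\e_s$ we have
$$\sum_s\e_s^2\,d\varphi_s^2=\sum_s\chi_s(r_s)\,dr_s^2,$$
where $\chi_s$ is smooth, supported in $[s-1/4,s+1/4]$, and bounded by a constant times $\max(\e_{s-1},\e_s,\e_{s+1})^2$. Choose the $\e_s$ so that $\chi_s\leq c_s/4$ for all $s$, and let
$$g_s=g-\frac{\chi_s(r_s)}{\cos^2\beta(r_s-s)}\,dr_s^2\quad\mbox{on }M_s.$$
Since $\varphi_s=\cos\beta(r_s-s)$ wherever $\chi_s(r_s)\neq0$, we obtain
\begin{equation}\label{eq:final}
\sum_s\varphi_s^2\,g_s+\sum_s\e_s^2\,d\varphi_s^2=g.
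\end{equation}

The tensor $g_s$ is the sum of $g-c_s|du_s|^2$ and of the tensor induced by $\sqrt{c_s}\,u_s$ after a reparametrization of its first component. So it is induced by a map into $\R^{N'}$ that is injective on $D_s$, with $N'\leq Cn^{5/3}$ independent of $s$.

Choose disjoint nonempty open sets $B_s\subset\Sf^2$. Compose each coordinate of this map with a sufficiently long embedded unit-speed arc in $(\e_s/\sqrt{N'})B_s$. We get an injective map $F_s\colon D_s\to\R^{3N'}$ with $|F_s|=\e_s$ that induces $g_s$. By (\ref{eq:rot}) and (\ref{eq:final}),
$$F=\Big(\sum_{s\ \mathrm{even}}\varphi_sF_s,\ \sum_{s\ \mathrm{odd}}\varphi_sF_s\Big)\colon M\to\R^{6N'}$$
is an isometric immersion.

At each point $x$, one of the two components of $F$ is nonzero. Its direction determines first $s$, through $B_s$, and then $F_s(x)$. Hence $F$ is injective. If $F(x_p)\to F(x)$, the same observation shows that $x_p$ eventually lies in the compact set $D_s$, so $x_p\to x$. Thus $F$ is an embedding.\qed

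\begin{remark}{\em For compact flat or hyperbolic manifolds, the least possible $N$ therefore lies between $2n$ and $Cn^{5/3}$. The exponent comes from balancing the two terms of $k(n+m^3)$, with $k$ of order $n/m$. We do not know whether a bound linear in $n$ holds for all compact hyperbolic manifolds. The construction uses cut-off functions in an essential way, and gives no information on real analytic embeddings.}
\end{remark}

\end{document}
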